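\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\1}{{\bf 1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QP}{\mathcal{Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\hV}{\widehat{V}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

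\begin{document}

\begin{center}
{\large\bf A converse to the finiteness of conformal blocks\\ over elliptic curves}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip 2ex
\noindent
{\small
\textbf{Abstract:}
Let $V$ be a simple, self-dual, strongly finitely generated vertex operator algebra of CFT type. We prove that if the conformal blocks of $V$ over elliptic curves are finite dimensional, or merely if the character of $V$ satisfies a modular linear differential equation, then the associated variety of $V$ has finitely many symplectic leaves. This is the converse of a theorem of Arakawa and Kawasetsu. In particular, the graded dimension of $V$ decides whether $V$ is quasi-lisse.
}

\section*{Introduction}

Abe and Nagatomo \cite{AN} proved that conformal blocks of a $C_2$-finite vertex operator algebra (VOA) $V$ are finite dimensional. Over elliptic curves less is needed. Arakawa and Kawasetsu \cite{AK} showed that it is enough for $V$ to be \textit{quasi-lisse}, which means that the Poisson variety $X_V$ defined by $V/C_2(V)$ has finitely many symplectic leaves. They deduced that the character of $V$ then satisfies a modular linear differential equation (MLDE). In this paper we prove the converse: a simple, self-dual, strongly finitely generated VOA whose character satisfies an MLDE is quasi-lisse. The main difficulty is that symplectic leaves need not be algebraic, so that a family of leaves does not visibly contradict the simplicity of $V$.

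Since \cite{MMS}, MLDE's have been used to search for conformal field theories, and so one wants to know what such an equation says about the algebra behind it. Gaberdiel and Keller \cite{GK} asked whether it must come from a null vector. The question became more pressing with the work of Beem and Rastelli \cite{BR} on four dimensional superconformal theories, where $X_V$ is expected to be the Higgs branch and the character is the Schur index, which is far easier to compute. The implication from geometry to differential equations has recently been extended in \cite{AEL}. To our knowledge the opposite implication has remained open.

The closest earlier work is that of Dong, Gao, Ren and Zhu \cite{DGRZ}. They assume that $V$ is simple and strongly finitely generated and that the Virasoro element is algebraic in Zhu's algebra. They prove, among other things, that the Euler vector field on $X_V$ is then Hamiltonian at each point. This makes every leaf a cone, but does not bound the number of leaves. We show that their hypothesis also implies that $V$ is quasi-lisse (Corollary \ref{cor:zhu}).

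Our method for estimating characters comes from \cite{AN}. There a global vertex operator with prescribed behaviour at the marked points acts, to leading order, at one point only, and the finitely many orders lost to Weierstrass gaps are shown to be harmless. We prescribe zeros instead of poles, which turns a spanning argument into a proof of linear independence, and we again set aside finitely many exceptional modes. The outcome is a sharp upper bound for the character of the vertex algebra $\A_p$ that \cite{DGRZ} attach to a point $p\in X_V$. An MLDE says that this bound is attained up to a constant factor. The bound, and its use to exclude oscillators and to construct a grading operator at $p$ (Proposition \ref{prop:D}), are due to \cite{DGRZ} under their hypothesis. We include proofs because our hypothesis is different.

The remaining steps are new. We compare $\A_p$ with the algebra at an infinitely near point, and find that the completed local ring of $X_V$ at $p$ has no negative weights. It follows that the symplectic form along the leaves acquires no poles on blowing up. Positivity theorems of Campana and P\u{a}un then exclude families of leaves. These two geometric arguments are modelled on the use of positive weights in \cite{N} and on the study of Fano foliations in \cite{AD,D}.

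Section 1 fixes notation and describes the asymptotics of a character satisfying an MLDE. Section 2 recalls the quasi-lisse condition, conformal blocks and the algebras $\A_p$. The character estimates are in section 3. Section 4 contains the main argument and ends with Theorem \ref{thm:main} and its corollaries, including a criterion for $C_2$-finiteness. Examples are given in section 5.

Strong finite generation, which is part of the definition of quasi-lisse, is assumed throughout. We do not decide whether nilpotency of the Virasoro element in $V/C_2(V)$ alone implies that $V$ is quasi-lisse.

\section{Vertex operator algebras and their characters}

All vertex algebras are purely even, and we write $Y(a,z)=\sum_n a(n)z^{-n-1}$. A \textit{M\"obius vertex algebra} is a vertex algebra $A=\bigoplus_{n\in\frac12\N}A(n)$ with compatible operators $L_{-1},L_0,L_1$, such that $A(0)=\C\1$ and $\dim A(n)<\infty$. A VOA has in addition integral weights and a Virasoro element $\omega$. We denote by $\varepsilon:A\to\C$ the coefficient of $\1$, and by $\QP(h)$ the space of quasi-primary vectors of weight $h$. For $x\in\QP(h)$ we put $x_m=x(m+h-1)$. We have
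\begin{equation}\label{eq:L1}
[L_1,x(n)]=(2h-n-2)\,x(n+1).
\end{equation}

\begin{definition}
A M\"obius vertex algebra is \textit{self-dual} if it has a nondegenerate invariant bilinear form.
\end{definition}

This holds if and only if $A$ is simple and $L_1A(1)=0$ (see \cite{L}; for half-integral weights one reads $(-1)^{L_0}$ as $e^{\pi iL_0}$). In that case the adjoint of $x_m$ is a nonzero multiple of $x_{-m}$, and
\begin{equation}\label{eq:dec}
A=\C\1\oplus\bigoplus_{h>0,\ j\geq0}L_{-1}^j\QP(h).
\end{equation}
The function $\varepsilon(Y(x,z)y)$ vanishes for quasi-primary vectors of different weights and is nondegenerate on each $\QP(h)$. Differentiating it, we see that the pairing
\[
\langle a,b\rangle=\varepsilon(a(2n-1)b)\qquad(a,b\in A(n))
\]
is nondegenerate on $A(n)$.

\begin{definition}
For $t>0$ we set $H_A(t)=\sum_n\dim A(n)\,e^{-tn}$ and
\[
G_A=\limsup_{t\to0}\,t\log H_A(t).
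\]
If $G_A<\infty$ we put $\vol(A)=\limsup_{t\to0}e^{-G_A/t}H_A(t)$.
\end{definition}

Let $A(\leq n)$ be the sum of the weight spaces of weight at most $n$. The inequality $\dim A(\leq n)\leq e^{tn}H_A(t)$ and summation over $n$ give
\begin{equation}\label{eq:G}
G_A=\limsup_{n\to\infty}\ (\log\dim A(\leq n))^2/4n .
\end{equation}
This is finite when $A$ is strongly finitely generated.

The character of a VOA $V$ of central charge $c$ is $\chi_V(\tau)=\sum_n\dim V(n)\,q^{n-c/24}$, where $q=e^{2\pi i\tau}$. By an MLDE we mean an equation $\sum_{j=0}^N g_j\vartheta^j\chi=0$. Here $\vartheta^j$ is the iterated Serre derivative starting in weight $0$, the $g_j$ are holomorphic modular forms for $SL_2(\Z)$ of weights $w-2j$ for some $w$, and $g_N\neq0$. The equation need not be monic.

\begin{lemma}\label{lem:mlde}
If $G_V<\infty$ and $\chi_V$ satisfies an MLDE, then $\vol(V)>0$.
\end{lemma}
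\begin{proof}
The holomorphic solutions form a finite dimensional space stable under $SL_2(\Z)$. Put $f(\tau)=\chi_V(-1/\tau)$. Bringing $\tau\mapsto\tau+1$ to Jordan form, we write $f$ as a finite sum $\sum_j\tau^{k_j}q^{r_j}f_j(q)$, with $k_j\in\N$ and $f_j$ holomorphic on the punctured disc. Each $q^{r_j}f_j$ is a combination, with coefficients in $\C[\tau]$, of finitely many translates of $f$. Since $G_V<\infty$, the function $f$ grows at most exponentially in vertical strips. So the $f_j$ are meromorphic at $0$, and
\[
f(iy)=y^ke^{ay}\,(\Theta(y)+o(1))\qquad(y\to\infty),
\]
where $k\in\N$, $a$ is real, and $\Theta$ is a nonzero finite sum of exponentials with purely imaginary exponents. Thus $\limsup|\Theta|>0$. As $H_V(t)=e^{-ct/24}f(2\pi i/t)$, we obtain $G_V=2\pi a$ and $\vol(V)>0$.
\end{proof}

\section{Finiteness conditions and conformal blocks}

From now on $V$ is a strongly finitely generated VOA. Then $R=V/C_2(V)$ is a finitely generated graded Poisson algebra whose bracket has degree $-1$. Let $X=X_V$ be its reduced spectrum. We regard a point $p\in X$ as a linear form on $V$, so that the vertex of the cone $X$ is $\varepsilon$. Let $X_{2j}$ be the reduced locus where the Poisson tensor has rank at most $2j$. Its irreducible components are conical Poisson subvarieties.

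\begin{definition}[\cite{AK}]
$V$ is \textit{quasi-lisse} if $X$ has finitely many symplectic leaves, or equivalently if $\dim X_{2j}\leq2j$ for all $j$.
\end{definition}

Let $O$ be the $\C[g_2,g_3]$-submodule of $V[g_2,g_3]$ generated by all $a(0)b$ and $\Res_z\wp(z;g_2,g_3)Y(a,z)b$ with $a,b\in V$. The \textit{conformal block} of $V$ over the elliptic curve with invariants $g_2,g_3$ is the dual of the corresponding fibre of $V[g_2,g_3]/O$.

\begin{theorem}[\cite{AK}]\label{thm:AK}
If $V$ is quasi-lisse, then its conformal blocks over elliptic curves are finite dimensional and $\chi_V$ satisfies a monic MLDE.
\end{theorem}

\begin{lemma}\label{lem:blocks}
If the conformal block of $V$ over every elliptic curve is finite dimensional, then $\chi_V$ satisfies an MLDE.
\end{lemma}
\begin{proof}
The algebra $V$ is defined over a countable field. Taking values of $g_2,g_3$ algebraically independent over that field, we see that the graded module $V[g_2,g_3]/O$ has finite rank. Hence the vectors $L_{-2}^j\1$ satisfy a nontrivial homogeneous relation in it. Zhu's trace function \cite{Z}, taken as a formal $q$-series, vanishes on $O$. It sends $L_{-2}^j\1$ to a nonzero multiple of $\vartheta^j\chi_V$ plus lower derivatives with modular coefficients. So the relation gives an MLDE.
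\end{proof}

For $p\in X$ and $i\geq1$ we put
\[
E_i=\{\,a\in V\mid p(a(m)V)=0\mbox{ for all }m<i-1\,\}.
\]
For $s\in\frac12\Z$ let $\G^s$ be the span of the vectors $a_1(m_1)\cdots a_k(m_k)\1$ with $a_j\in E_{i_j}$ and $\sum_j(i_j/2-m_j-1)\geq s$. Let $\rho_n(p)$ be the rank of the bilinear form $p(a(n-1)b)$ on $V$.

\begin{theorem}[{\cite[Theorem 4 and section 3]{DGRZ}}]\label{thm:DGRZ}
We have $\G^0=V$, $\G^{1/2}=\ker p$, $\G^i\subset E_i\subset\G^{i/2}$ and $\G^s(m)\G^{s'}\subset\G^{s+s'-m-1}$. The graded vertex algebra $\A_p=\bigoplus_s\G^s/\G^{s+1/2}$ is a self-dual M\"obius vertex algebra, and
\begin{equation}\label{eq:rho}
H_{\A_p}(t)=1+\frac{1-x}{1+x}\sum_{n\geq1}\rho_n(p)\,x^n,\qquad x=e^{-t/2}.
\end{equation}
In particular $\dim\A_p(1/2)$ is the rank of the Poisson tensor at $p$.
\end{theorem}

The image of $a\in\G^s$ in $\A_p(s)$ is called its \textit{symbol}.

\section{Global vertex operators and growth}

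For a polynomial $f$ and $u\in A$ we consider the global vertex operator $u[f]=\Res_zf(z)Y(u,z)$ on the projective line. It kills $\1$, and
\begin{equation}\label{eq:comm}
[u[f],Y(a,z)]=\sum_{i\geq0}\frac{f^{(i)}(z)}{i!}\,Y(u(i)a,z).
\end{equation}

\begin{lemma}\label{lem:interp}
If $A$ is self-dual, then $(\dim A(n))^k\leq\dim A(\leq nk^2)$ for all $n>0$ and $k\geq1$.
\end{lemma}
\begin{proof}
Fix distinct points $z_1,\ldots,z_k\in\C$ and put
\[
f_j(z)=(z-z_j)^{2n-1}\prod_{i<j}(z-z_i)^{2n}.
\]
For $u_1,\ldots,u_k\in A(n)$ let $\varphi_j=\varepsilon\circ u_1[f_1]\cdots u_j[f_j]$. The operator $u_j[f_j]$ lowers weights by at most $n(2j-1)$. Hence $\varphi_k$ vanishes in weights above $nk^2$.

Let $a_1,\ldots,a_k\in A(n)$. Matrix coefficients of products of vertex operators are rational functions, which we evaluate at the $z_i$. Since $u_j(l)a_i=0$ for $l\geq2n$, formula (\ref{eq:comm}) shows that $u_j[f_j]$ acts as zero at $z_i$ for $i<j$. At $z_j$ it turns $a_j$ into $c_j\langle u_j,a_j\rangle\1$, where $c_j\neq0$ depends only on $n$ and the points. By induction,
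\[
\varphi_k\big(Y(a_1,z_1)\cdots Y(a_k,z_k)\1\big)=\prod_jc_j\langle u_j,a_j\rangle .
\]
Thus $u_1\otimes\cdots\otimes u_k\mapsto\varphi_k$ embeds $A(n)^{\otimes k}$ in the dual of $A(\leq nk^2)$.
\end{proof}

\begin{proposition}\label{prop:upper}
If $A$ is self-dual and $G_A<\infty$, then $H_A(t)\leq e^{G_A/t}$ for all $t>0$.
\end{proposition}
\begin{proof}
Letting $k\to\infty$ in Lemma \ref{lem:interp} and using (\ref{eq:G}), we get $\dim A(n)\leq e^{2\sqrt{G_An}}$. We apply this to the self-dual algebra $A^{\otimes m}$:
\[
H_A(t)^m\leq\sum_ne^{2\sqrt{mG_An}-tn}
=e^{mG_A/t}\sum_ne^{-t(\sqrt n-\sqrt{mG_A}/t)^2}.
\]
For fixed $t$ the last sum is $O(m)$. Take $m$-th roots and let $m\to\infty$.
\end{proof}

\begin{lemma}\label{lem:osc}
Let $A$ be self-dual with $G_A<\infty$.

\noindent{\rm (1)} If $x(0)=0$ for some nonzero $x\in\QP(h)$ with $h\geq1$, then $\vol(A)=0$.

\noindent{\rm (2)} If $\dim A(1/2)=2r$, then $\vol(A)\leq2^{-r}$.
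\end{lemma}
\begin{proof}
Let $x$ be as in (1), or let $h=1/2$ and $0\neq x\in A(1/2)$. By (\ref{eq:L1}) we have $x(j)=0$ for $0\leq j\leq2h-2$. Hence for $y\in\QP(h)$
\[
[x_m,y_n]=\binom{m+h-1}{2h-1}\langle x,y\rangle\,\delta_{m+n,0},
\]
and the binomial coefficient is nonzero for $|m|\geq h$. Choose $y$ with $\langle x,y\rangle\neq0$, taking $y=x$ if possible. Let $C=\bigcap_{m\geq h}\ker x_m$ be the commutant of $x$, which is a M\"obius subalgebra. Let $B$ be the quotient of $C$ by the radical of the invariant form. Then $B$ is self-dual.

Treating one pair $x_m,y_{-m}$ at a time, we find that $A$ is the direct sum of the images of $C$ under the ordered monomials in the $y_{-m}$ $(m\geq h)$, and that these monomials act injectively. So $H_A=\Pi_hH_C$, where
\[
\Pi_h(t)=\prod_{j\geq0}(1-e^{-t(h+j)})^{-1}\sim c_h\,t^{h-1/2}e^{\pi^2/6t},\qquad c_{1/2}=2^{-1/2}.
\]
The orthogonal complement of $C$ is $\sum_{m\geq h}x_{-m}A$. If $y=x$ it meets $C$ in zero, and $H_A=\Pi_hH_B$.

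Otherwise $\langle x,x\rangle=0$. The $x_{-m}$ then preserve $C$ and commute with the $y_{-n}$, so the radical is $\sum_{m\geq h}x_{-m}C$. Each $y_m$ with $m\geq h$ acts locally nilpotently on $C/\sum_{h\leq n<m}x_{-n}C$, and $[x_{-m},y_m]$ is a nonzero scalar. Hence $x_{-m}$ is injective on this quotient, and $H_A=\Pi_h^2H_B$.

Now (1) follows from Proposition \ref{prop:upper} applied to $B$. For $h=1/2$ the pairing is alternating, so $\vol(A)=\vol(B)/2$ and $\dim B(1/2)=2r-2$. This gives (2) by induction.
\end{proof}

\begin{proposition}\label{prop:sandwich}
For every $p\in X$ and $t>0$ we have
\[
H_{\A_\varepsilon}(t)\leq H_{\A_p}(t)\leq e^{G_V/t}.
\]
If $V$ is self-dual, then $H_{\A_\varepsilon}=H_V$.
\end{proposition}
\begin{proof}
The rank $\rho_n$ is lower semicontinuous and constant on $\C^\times$-orbits. So $\rho_n(p)\geq\rho_n(\varepsilon)$, and (\ref{eq:rho}) gives the first inequality. If $V$ is self-dual, then (\ref{eq:dec}) gives $\rho_n(\varepsilon)=\sum_{i=1}^n(n-i+1)\dim\QP(i/2)$, and (\ref{eq:rho}) gives the last assertion.

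For the second inequality it suffices, by Proposition \ref{prop:upper}, to show that $G_{\A_p}\leq G_V$. Take $M$ homogeneous strong generators of weight at most $d$, and replace each generator $u$ by $u-p(u)\1$. Fix $J\geq1$. The space $V$ is spanned by ordered monomials in the $u(-j-1)$, $j\geq0$, applied to $\1$, where we place the factors with $j<J$ on the left. Modulo $\G^{n+1/2}$ we need only the monomials with $\sum(j+1/2)\leq n$. Such a monomial has at most $n/J$ factors with $j\geq J$, and they produce a vector of weight at most $n+dn/J$. There are at most $(2n+1)^{MJ}$ choices for the other factors. Therefore
\[
\dim\A_p(\leq n)\leq(2n+1)^{MJ}\dim V(\leq n+dn/J).
\]
By (\ref{eq:G}) we get $G_{\A_p}\leq(1+d/J)G_V$. Now let $J\to\infty$.
\end{proof}

\section{Finiteness of symplectic leaves}

Up to and including Theorem \ref{thm:leaves} we assume that
\begin{equation}\label{eq:star}
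\limsup_{t\to0}\ e^{-G_V/t}H_{\A_\varepsilon}(t)>0.
\end{equation}
For self-dual $V$ this says that $\vol(V)>0$. By Proposition \ref{prop:sandwich} it implies $G_{\A_p}=G_V$ and $\vol(\A_p)>0$ for all $p$.

All extension fields of $\C$ below have the cardinality of $\C$. If such a field $K$ is algebraically closed, then it is isomorphic to $\C$, and $V_K=V\otimes K$ again satisfies (\ref{eq:star}). Thus our statements about points of $X$ also hold for $K$-valued points.

We call an operator $D$ a \textit{derivation of type $\kappa$} if
\[
D(a(n)c)=(Da)(n)c+a(n)Dc-\kappa(n+1)\,a(n)c .
\]
For every $b\in V$ the operator $L_0-b(0)$ is a derivation of type $1$.

\begin{proposition}\label{prop:D}
For each $p\in X$ there is $b\in V$ such that $D=L_0-b(0)$ preserves all $\G^s$ and acts on $\A_p(s)$ as the scalar $s$. In particular $p\circ D=0$, so the Euler vector field of $X$ is Hamiltonian at $p$.
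\end{proposition}
\begin{proof}
Suppose that $e=\omega-p(\omega)\1+L_{-1}b$ lies in $\G^s$, where $0<s\leq2$. This holds for $s=1/2$ and $b=0$. By (\ref{eq:dec}) we may change $b$ so that the symbol $x\in\A_p(s)$ of $e$ is quasi-primary. The operator $e(0)=L_{-1}$ raises the filtration by $1$. If $s<2$ this gives $x(0)=0$. Then $x=0$, by nondegeneracy when $s=1/2$ and by Lemma \ref{lem:osc} otherwise, and so $e\in\G^{s+1/2}$.

We thus arrive at $s=2$, where $x(0)=L_{-1}$. By (\ref{eq:L1}), $x(1)$ is the grading operator of $\A_p$. We take $D=e(1)$.
\end{proof}

The filtration $\G^s$ may fail to detect some directions of $X$ at $p$, and Proposition \ref{prop:D} says nothing about the eigenvalues of $D$ in those directions. The next result controls them.

\begin{proposition}\label{prop:weights}
The completed local ring $\OO$ of $X$ at any point $p$ has a grading $\OO=\prod_{\alpha\in\Q_{\geq0}}\OO_\alpha$ for which the Poisson bracket has degree $-1$.
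\end{proposition}
\begin{proof}
\textit{Step 1: the grading.}
Let $\NN^s$ be the span of the vectors $a_1(-n_1)\cdots a_k(-n_k)\1$ with $a_i\in\ker p$, $n_i\geq1$ and $\sum n_i\geq s$. It has finite codimension in $V$, and $\NN^{2s}\subset\G^s$. Its image in $R$ is the $s$-th power of the maximal ideal of $p$. We have
\[
V(m)\NN^s\subset\NN^{s-m-1},\qquad \NN^s(m)V\subset\NN^{s-m-1}.
\]
The first inclusion is clear for $m<0$, and follows for $m\geq0$ from the commutator formula by induction on $k$. The second follows by skew symmetry, since $L_{-1}\NN^s\subset\NN^{s+1}$. So all products extend continuously to $\hV=\varprojlim V/\NN^s$, and $\hV$ maps onto $\OO$.

Let $D$ be as in Proposition \ref{prop:D}. Since $DV\subset\ker p$, it preserves each $\NN^s$. Fix a $\Q$-linear map $\nu:\C\to\Q$ with $\nu(1)=1$. Let $S$ be the operator on $\hV$ which acts by $\nu(\alpha)$ on the generalized $\alpha$-eigenspace of $D$ in each $V/\NN^s$. It is a derivation of type $1$ commuting with $D$. Its eigenspaces give gradings $\hV=\prod_{\alpha\in\Q}\hV_\alpha$ and $\OO=\prod_{\alpha\in\Q}\OO_\alpha$, with bracket of degree $-1$. As $D$ splits the filtration $\G$, we also have a surjection
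\[
\theta:\hV\longrightarrow\varprojlim V/\G^s\cong\prod_n\A_p(n)
\]
which preserves products and weights. In particular $\theta(\hV_\alpha)=0$ for $\alpha<0$. We suppose that $\OO$ has a nonzero element of negative weight, and derive a contradiction.

\textit{Step 2: an invariant curve.}
Since $\OO$ is reduced, its weights are unbounded below. Choose homogeneous generators of its maximal ideal, and let $I$ be the ideal generated by those of nonnegative weight. It contains every homogeneous nonunit of nonnegative weight, so it is $D$-stable. If $\OO/I$ were finite dimensional, then $\OO$ would be finite over the closed subalgebra generated by those generators, and its weights would be bounded below. Hence $\OO/I$ is the completion of a negatively graded algebra of positive dimension.

By Borel's fixed point theorem, $D$ fixes a point of the projective spectrum of that algebra. Normalizing the corresponding curve, we obtain a nonconstant local homomorphism $\gamma:\OO\to\C[[\lambda]]$, which we also regard as a map on $\hV$. It satisfies
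\[
\gamma=p\ \mbox{ on }\hV_0,\qquad \gamma\circ D=\kappa\,\gamma\circ S
\]
for some $\kappa\in\C$. There are an integer $\ell>0$ and $u\in\hV_{-\ell}$ with $\gamma(u)\neq0$. Since $D$ is invertible on $\hV_{-\ell}$, we have $\kappa\neq0$.

\textit{Step 3: the order of vanishing at $\gamma$.}
Let $K$ be an algebraic closure of $\C((\lambda))$. Then $\gamma$ is a $K$-valued point of $X$. We denote the objects attached to it by $E_i'$, $\G'^s$, $\A'$ and $D'=L_0-b'(0)$.

The finite dimensional space $V_K/E_i'$ is defined over $\C((\lambda))$, and its dual is spanned by the forms $a\mapsto\gamma(a(m)c)$ with $c\in V$ and $m<i-1$. So a sequence in $V$ converging in $\hV$ converges $\lambda$-adically in $V_K/E_i'$. This defines a $K$-linear map
\[
\Phi:\hV_K=\hV\otimes K\longrightarrow\varprojlim V_K/E_i'=\varprojlim V_K/\G'^s ,
\]
which by continuity preserves all products and $\gamma$. For $w\in\hV_K$ let $\ord w\in\frac12\N\cup\{\infty\}$ be the order of $\Phi(w)$ for the filtration $\G'$. If it is finite, $w$ has a nonzero symbol in $\A'(\ord w)$.

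The operator $N=D-\kappa S$ is a derivation of type $1-\kappa$ with $\gamma\circ N=0$. It therefore preserves
\[
\widehat E_i=\{\,w\in\hV_K\mid\gamma(w(m)\hV)=0\mbox{ for all }m<i-1\,\}.
\]
This space is the kernel of $\hV_K\to V_K/E_i'$, so its elements have order at least $i/2$. A vector of order at least $s$ is the sum of an element of $\G'^s$ and an element of $\widehat E_{2s+1}$. Applying the Leibniz rule to the vectors that span $\G'^s$, we conclude that $\ord Nw\geq\ord w$.

Put $M_n=\hV_n\otimes K$. For $w\in M_n$ we have $Dw=Nw+\kappa nw$, and so $\ord Dw\geq\ord w$. On the other hand $D=D'+c(0)$ with $c\in\G'^{1/2}$, and $D'$ preserves the filtration. Let $\beta\in\A'(1/2)$ be the symbol of $c$. Then the symbol of any $w\in M_n$ is killed by $\beta(0)$.

We have $\beta\neq0$, because $\gamma(Du)=-\kappa\ell\gamma(u)\neq0$. Hence $[\beta(0),\beta^*(-1)]=1$ for some $\beta^*\in\A'(1/2)$, and $\beta(0)$ maps $\A'(s)$ onto $\A'(s-1/2)$. Fix $s\in\frac12\N$, and let $M_n^{>s}$ consist of the vectors in $M_n$ of order greater than $s$. Summing the dimensions of the kernels of $\beta(0)$ in weights up to $s$, we get
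\begin{equation}\label{eq:count}
d_n:=\dim M_n/M_n^{>s}\leq\dim\A'(s)\qquad\mbox{for all }n.
\end{equation}

\textit{Step 4: counting.}
The symbol of $u$ is a nonzero multiple of $\1$. So $u(-1)$ preserves orders and induces an injection $M_{n+\ell}/M_{n+\ell}^{>s}\to M_n/M_n^{>s}$. Let $n\in\frac12\N$ with $n\leq s$. Since $\theta(u)=0$, the cokernel maps onto $(\A_p(n)\otimes K)/\theta(M_n^{>s})$. For $w,w'\in M_n^{>s}$ the vector $w(2n-1)w'$ lies in $M_0$ and has positive order. Thus
\[
\langle\theta w,\theta w'\rangle=p(w(2n-1)w')=\gamma(w(2n-1)w')=0 .
\]
So $\theta(M_n^{>s})$ is isotropic, and $d_n-d_{n+\ell}\geq\frac12\dim\A_p(n)$. We add these inequalities for $n=s,\,s-\ell,\ldots$ and use (\ref{eq:count}):
\[
\sum_{j\geq0}\dim\A_p(s-j\ell)\leq2\dim\A'(s).
\]
This holds for all $s$. By Proposition \ref{prop:sandwich},
\[
H_{\A_\varepsilon}(t)\leq H_{\A_p}(t)\leq2(1-e^{-\ell t})H_{\A'}(t)\leq2\ell t\,e^{G_V/t},
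\]
which contradicts (\ref{eq:star}).
\end{proof}

The rest of the argument is geometric. Let $\phi:R\to K$ be a point of $X$ with values in a field. A tangent vector $v$ at $\phi$ is \textit{Hamiltonian} if $v=\sum_ac_a\,\phi(\{f_a,\cdot\,\})$ with $c_a\in K$ and $f_a\in R$. The symplectic form on Hamiltonian vectors is $\varpi(v,v')=\sum_ac_av'(f_a)$.

\begin{lemma}\label{lem:poles}
Suppose that $\dim X_{2j}\leq2j$ for all $j<r$. Let $k\supset\C$ be a field with commuting $\C$-derivations $\partial_1,\partial_2$, which act coefficientwise on $k[[\zeta]]$. Let $\phi:R\to k[[\zeta]]$ be a homomorphism of $\C$-algebras. Assume that over $k((\zeta))$ the Poisson tensor has rank $2r$ at $\phi$ and that $\partial_1\phi,\partial_2\phi$ are Hamiltonian. Then $\varpi_\phi:=\varpi(\partial_1\phi,\partial_2\phi)$ lies in $k[[\zeta]]$, and it is divisible by $\zeta$ if $\partial_1\phi$ is.
\end{lemma}
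\begin{proof}
We may assume that $k$ is algebraically closed. We use descending induction on the rank $2j$ at the point $p=\phi\bmod\zeta$. If $j=r$, the image of the Poisson matrix over $k[[\zeta]]$ is a direct summand. The coefficients $c_a$ of $\partial_1\phi$ can then be chosen in $k[[\zeta]]$, and divisible by $\zeta$ if $\partial_1\phi$ is. This proves both assertions.

Let $j<r$. Composing with the Taylor expansion $k\to k[[z_1,z_2]]$, we turn $\phi$ into a local homomorphism $\OO\to k[[z_1,z_2,\zeta]]$, where $\OO$ is the completed local ring of $X_k$ at $p$. The $\partial_i$ become $\partial/\partial z_i$, and orders in $\zeta$ are unchanged. The formal Darboux--Weinstein decomposition (see \cite{K}) reads
\[
\OO=k[[f_1,g_1,\ldots,f_j,g_j]]\,\widehat\otimes\,\mathcal C,
\]
where the $f_i,g_i$ are Darboux coordinates and $\mathcal C$ is their Poisson centralizer. The coordinates can be chosen homogeneous for the grading of Proposition \ref{prop:weights}. Indeed, start from homogeneous nonunits $f,g$ with $\{f,g\}(p)=1$. The solution $g'\in g\OO$ of $\{f,g'\}=1$ is unique, hence homogeneous, and one continues in the centralizer of $f,g'$. So the maximal ideal $\m$ of $\mathcal C$ has homogeneous generators $x_a$ of weights $\alpha_a\geq0$.

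A Poisson subvariety through $p$ has dimension at least $2j$. Applying this to the singular locus of $X_{2j}$, we see that $X_{2j}$ is smooth of dimension $2j$ at $p$. Its ideal in $\OO$ is therefore $\m\OO$. Since $\phi\bmod\zeta$ has rank $2j$, every $\phi(x_a)$ is divisible by $\zeta$.

Write $\varpi_\phi=\varpi_0+\varpi_1$ according to the two factors of $\OO$. The term $\varpi_0$ comes from $\sum df_i\wedge dg_i$ and has both required properties. It suffices to show that $\varpi_1$ is divisible by $\zeta$. Put
\[
\kappa=\min_{\alpha_a>0}\ \ord_\zeta\phi(x_a)/\alpha_a>0,
\]
or $\kappa=1$ if $\phi(x_a)=0$ whenever $\alpha_a>0$. For a new variable $\lambda$ and a suitable integer $m$, define a local homomorphism $\phi':\OO\to k[[z_1,z_2,\lambda^{1/m},\zeta^{1/m}]]$ by
\[
\phi'(f_i)=\phi'(g_i)=0,\qquad\phi'(x_a)=(\lambda\zeta^{-\kappa})^{\alpha_a}\phi(x_a).
\]
The bracket on $\mathcal C$ has degree $-1$, and the $\partial_i$ kill $\lambda\zeta^{-\kappa}$. Hence $\phi'$ again has generic rank $2r$, its derivatives are Hamiltonian, and
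\[
\varpi_{\phi'}=\lambda\zeta^{-\kappa}\varpi_1 .
\]
If $\phi$ kills all $x_a$ of positive weight, then $\phi'$ does not involve $\lambda$, and so $\varpi_1=0$. Otherwise the reduction of $\phi'$ modulo $\zeta^{1/m}$ does not kill $\m$, and so has rank greater than $2j$. We apply the induction hypothesis over the fraction field of $k[[z_1,z_2,\lambda^{1/m}]]$. It shows that $\varpi_{\phi'}$ has no pole, whence $\ord_\zeta\varpi_1\geq\kappa>0$.
\end{proof}

We need two results on foliations. A foliation $\HH$ on a smooth variety is a saturated involutive subsheaf of the tangent sheaf, and $K_\HH=-c_1(\HH)$. A prime divisor is \textit{invariant} if $\HH$ is tangent to it.

\begin{theorem}[Campana--P\u{a}un \cite{CP1,CP2}]\label{thm:CP}
Let $\HH$ be a foliation on a smooth projective variety $P$.

\noindent{\rm (1)} If the minimal slope of $\HH$ with respect to some movable curve class is positive, then the leaves of $\HH$ are algebraic.

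\noindent{\rm (2)} Suppose that $\HH$ is induced by a surjective morphism $f:P\to Z$ with connected fibres onto a smooth projective variety. Let $B$ be a $\Q$-divisor with simple normal crossing support and coefficients in $[0,1)$, all of whose components dominate $Z$. If $K_F+B|_F$ is $\Q$-linearly equivalent to an effective divisor on the general fibre $F$, then $K_\HH+B$ is pseudo-effective.
\end{theorem}

\begin{theorem}\label{thm:leaves}
A strongly finitely generated VOA satisfying {\rm (\ref{eq:star})} is quasi-lisse.
\end{theorem}
\begin{proof}
Suppose not, and let $r$ be minimal with $\dim X_{2r}>2r$. By Proposition \ref{prop:D} we have $X_0=\{\varepsilon\}$, so $r\geq1$. Let $Y$ be the normalization of a component of $X_{2r}$ of dimension greater than $2r$. The grading extends to $\C[Y]$, and so does the Poisson bracket, by Seidenberg's theorem on derivations. The Hamiltonian vector fields define a foliation $\F$ of rank $2r$ on $Y$. It contains the Euler field, again by Proposition \ref{prop:D}. The form $\varpi^r$ is a rational section of $\det\F^*$ of weight $r$.

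\textit{Step 1: poles of $\varpi$.}
Let $\widetilde\Gamma$ be a non-invariant prime divisor on a smooth variety mapping birationally to $Y$. At a general point of $\widetilde\Gamma$ choose formal coordinates $w_i$ such that $\widetilde\Gamma=\{w_1=0\}$ and $\F$ is spanned by $\partial/\partial w_1,\ldots,\partial/\partial w_{2r}$. Let $\varpi_{ij}$ be the coefficients of $\varpi$. We substitute $\zeta w_1$ for $w_1$ and apply Lemma \ref{lem:poles}, with $k$ the fraction field of $\C[[w]]$. Its first assertion shows that $\varpi_{ij}$ is regular along $\widetilde\Gamma$ for $i,j>1$. Its second shows that $w_1\varpi_{1j}$ vanishes there. So $\varpi^r$ has no pole along $\widetilde\Gamma$.

\textit{Step 2: passage to the projective variety.}
Let $P_0=\operatorname{Proj}\C[Y]$, of dimension $n\geq2r$, and let $\mu:P\to P_0$ be a projective resolution. Then $\F$ descends to a foliation $\bar\F$ of rank $2r-1<n$ on $P$. Choose a rational function $s$ of weight $1$ on $Y$; it exists because the bracket is nonzero of degree $-1$. It determines an ample $\Q$-divisor $\Lambda$ on $P_0$ representing $\OO(1)$. We write
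\[
\varpi^r=s^r\,\frac{ds}{s}\wedge\eta,\qquad \Delta=-\operatorname{div}\eta-r\mu^*\Lambda,
\]
where $\eta$ is a rational section of $\det\bar\F^*$. Then
\begin{equation}\label{eq:K}
K_{\bar\F}+\Delta+r\mu^*\Lambda\sim_\Q0 .
\end{equation}

Let $\Gamma$ be a prime divisor on $P$ with local equation $w$, and let $a/m$, in lowest terms with $m>0$, be its coefficient in $\mu^*\Lambda$. Extend $m\ord_\Gamma$ to the monomial valuation of $\C(Y)=\C(P)(s)$ with value $a$ on $s$. This valuation is nonnegative on $\C[Y]$, so it defines a divisor $\widetilde\Gamma$ over $Y$. Let $o$ be the order of $\varpi^r$ along $\widetilde\Gamma$. Coordinates at $\widetilde\Gamma$ are obtained from $(s,w)$ by a unimodular monomial substitution, which preserves $\frac{ds}s\wedge\frac{dw}w$ up to sign. It follows that the coefficient of $\Gamma$ in $\Delta$ is
\[
1-\frac{o+1}m\quad\mbox{if $\Gamma$ is not invariant},\qquad
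-\frac om\quad\mbox{if $\Gamma$ is invariant}.
\]
In the first case $\widetilde\Gamma$ is not invariant, so $o\geq0$ by Step 1 and the coefficient is less than $1$. If $\Gamma$ is not $\mu$-exceptional, then $\widetilde\Gamma$ is a divisor on $Y$ itself. There the Poisson tensor is regular, so $o\leq0$ and the coefficient is nonnegative in both cases. Thus $\mu_*\Delta\geq0$.

\textit{Step 3: a fibration.}
Put $\alpha=(\mu^*\Lambda)^{n-1}$. This movable class vanishes on exceptional divisors, so we may blow up $P$ without changing degrees. By (\ref{eq:K}), $\bar\F$ has positive degree. Let $\HH\neq0$ be the part of its Harder--Narasimhan filtration with positive slopes. The map $\bigwedge^2\HH\to\bar\F/\HH$ given by the Lie bracket vanishes by comparison of slopes, so $\HH$ is a foliation. Also $K_\HH\cdot\alpha\leq K_{\bar\F}\cdot\alpha$.

By Theorem \ref{thm:CP}\,(1) we may assume that $\HH$ is induced by a fibration $f:P\to Z$ with connected fibres and smooth $Z$. We have $\dim Z\geq1$, since $\HH$ has rank less than $n$. As $\bar\F$ is involutive and contains $\HH$, it is the inverse image of a foliation on an open subset of $Z$. Hence $K_{\bar\F}|_F\sim K_F$ for a general fibre $F$. A divisor dominating $Z$ is not invariant, and so has coefficient less than $1$ in $\Delta$.

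\textit{Step 4: the contradiction.}
Choose a prime divisor $\Theta_0$ on $P_0$ whose strict transform does not dominate $Z$, and a Cartier divisor $\Theta\geq\Theta_0$. We may assume that the exceptional divisors, $\Delta$ and $\mu^*\Theta$ together have simple normal crossings. For small rational $\delta>0$, choose a general effective $\Q$-divisor $M\sim_\Q r\Lambda-\delta\Theta$ with small coefficients. Then
\[
B_0=\Delta+\mu^*(\delta\Theta+M)\sim_\Q-K_{\bar\F}
\]
has simple normal crossing support, and its components dominating $Z$ have coefficients less than $1$. Let $B$ be the part of $B_0$ formed by those of these components that have positive coefficients.

On a general fibre we have $K_F+B|_F\sim_\Q(B-B_0)|_F\geq0$. So $K_\HH+B$ is pseudo-effective by Theorem \ref{thm:CP}\,(2). On the other hand $\mu_*(B_0-B)\geq\delta\Theta_0$, because $\mu_*\Delta\geq0$. Therefore
\[
0\leq(K_\HH+B)\cdot\alpha\leq(K_{\bar\F}+B)\cdot\alpha=(B-B_0)\cdot\alpha\leq-\delta\,\Theta_0\cdot\Lambda^{n-1}<0,
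\]
which is absurd.
\end{proof}

\begin{theorem}\label{thm:main}
Let $V=\bigoplus_{n=0}^\infty V(n)$, $V(0)=\C\1$, be a simple, self-dual, strongly finitely generated vertex operator algebra. The following conditions are equivalent.

\noindent{\rm (a)} $V$ is quasi-lisse.

\noindent{\rm (b)} The conformal block of $V$ over every elliptic curve is finite dimensional.

\noindent{\rm (c)} The character of $V$ satisfies an MLDE.

\noindent{\rm (d)} $\vol(V)>0$.

\noindent When they hold, $\vol(V)\leq2^{-(\dim X_V)/2}$.
\end{theorem}
\begin{proof}
Theorem \ref{thm:AK}, Lemma \ref{lem:blocks} and Lemma \ref{lem:mlde} give (a)$\Rightarrow$(b)$\Rightarrow$(c)$\Rightarrow$(d). By Proposition \ref{prop:sandwich}, condition (d) is (\ref{eq:star}), which implies (a) by Theorem \ref{thm:leaves}. For the last assertion take $p$ in a leaf of maximal dimension. Then $\vol(V)\leq\vol(\A_p)$ and $\dim\A_p(1/2)=\dim X_V$, so Lemma \ref{lem:osc}\,(2) applies.
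\end{proof}

\begin{corollary}\label{cor:C2}
Let $V$ be as in Theorem \ref{thm:main}. If $\vol(V)>1/2$, then $V$ is $C_2$-finite. This is the case when $\chi_V(-1/\tau)=\chi_V(\tau)$.
\end{corollary}
\begin{proof}
The theorem shows that $\dim X_V$ is even and less than $2$. If the character is invariant, then $H_V(t)\sim e^{\pi^2c/6t}$ and $\vol(V)=1$.
\end{proof}

The following consequence does not require self-duality.

\begin{corollary}\label{cor:zhu}
Let $V$ be a simple, strongly finitely generated VOA. If the class of $\omega$ in Zhu's algebra is algebraic over $\C$, then $V$ is quasi-lisse.
\end{corollary}
\begin{proof}
Under these hypotheses it is proved in \cite{DGRZ} that $H_{\A_\varepsilon}(t)\geq Ce^{G_V/t}$ for some $C>0$ and all $0<t\leq1$. So Theorem \ref{thm:leaves} applies.
\end{proof}

\section{Examples}

We illustrate the criterion, and show that neither the conclusion nor the simplicity assumption of Theorem \ref{thm:main} can be improved in the obvious way.

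\begin{example}[Free bosons]
The Heisenberg VOA of rank $d$ has character $\eta^{-d}$, so $e^{-G_V/t}H_V(t)$ is asymptotic to a multiple of $t^{d/2}$. Thus $\vol(V)=0$, in agreement with the fact that every point of $X_V=\C^d$ is a leaf. This character is modular of weight $-d/2$, so the weight $0$ in our definition of an MLDE is essential.
\end{example}

\begin{example}[An admissible level]
The simple affine VOA of $\mathfrak{sl}_2$ at level $-4/3$ has character $\eta(3\tau)^3/\eta(\tau)^3$, so $\vol(V)=3^{-3/2}$. Its associated variety is the nilpotent cone, of dimension $2$. Hence an MLDE does not imply $C_2$-finiteness, even when the character is a modular function.
\end{example}

\begin{example}[A degenerate lattice VOA]
Let $L=\Z\alpha$ be a positive definite even lattice. The lattice VOA $V_L$ is the sum of the Fock spaces $\pi_{n\alpha}$, $n\in\Z$. Filter it by the subspaces $\bigoplus_{|n|\leq m}\pi_{n\alpha}$, and let $V$ be the associated graded VOA. It is strongly generated by $\alpha(-1)\1$ and $e^{\pm\alpha}$. It has the same character as $V_L$, and this character satisfies an MLDE. But $V$ maps onto the Heisenberg VOA $\pi_0$, so it is not quasi-lisse. Thus Theorem \ref{thm:main} does not extend to all strongly finitely generated VOA's.
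\end{example}

\end{document}
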